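\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\p}{\mathsf p}
\newcommand{\q}{\mathsf q}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Bounded coupling and current fluctuations for half-line open ASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We couple half-line open ASEP, with arbitrary boundary rates, to ASEP on the integer line, the reservoir being replaced by Bernoulli initial data on the negative sites. Under this coupling the integrated currents of the two models differ by a random variable with exponential tails, uniformly in time. In the low and high density phases this holds at all locations at once, and in the remaining cases it holds at macroscopic distance from the boundary. We deduce the Baik--Ben Arous--P\'ech\'e transition that was predicted for the current away from the boundary, as well as convergence to the KPZ fixed point. We obtain a similar coupling for open ASEP on a segment, valid up to exponentially long times.
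\end{abstract}

\maketitle

\section{Introduction}

The current fluctuations of the asymmetric simple exclusion process (ASEP) on $\Z$ are by now well understood. Tracy and Widom computed the law of the integrated current for step and step Bernoulli initial data and found its large time limits \cite{TW09a,TW09}. The stationary case was solved in \cite{Agg18}, and convergence to the KPZ fixed point \cite{MQR21} is known for general initial data and in every characteristic direction \cite{ACH24}. Much less is known when ASEP lives on the positive integers and exchanges particles with a reservoir at the origin. The totally asymmetric half-line model is a last passage percolation problem and can be analyzed through Pfaffian formulas \cite{BR01,SI04,BBCS18,Zha24,DZ26}, but these methods do not extend to jumps in both directions.

For the partially asymmetric model, the limit theorems concern the current \emph{at the origin}. One choice of boundary rates was treated in \cite{BBCW18}. He \cite{He24} then treated all rates such that ejection is slower than injection, using identities related to \cite{IMS22}. Barraquand and Corwin \cite{BC24} found a Markov duality and a formula for the $q$-moments of the current at arbitrary locations, under a relation between the boundary rates and a lower bound on the boundary density. They pointed to the distribution of the current and its asymptotics as the problem that remained. See also \cite{GGGMW26} for recent formulas for transition probabilities. At macroscopic distance from the boundary, one expects the transition of Baik, Ben Arous and P\'ech\'e \cite{BBP05} between $F_{\rm GUE}$, $F_{\rm GOE}^2$ and Gaussian fluctuations. This picture goes back to Pr\"ahofer and Spohn \cite{PS02} in the totally asymmetric case, and it is stated as an open problem for ASEP in \cite[Remark 1.2]{He24}. Bulk limit theorems for other half-space models can be found in \cite{Zha26a,Zha26b}.

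In this paper we solve this problem by proving a much more precise statement. The injection and ejection rates determine a boundary density $\rho$. Remove the reservoir, and instead fill the sites of $\Z_{\le0}$ at time zero with independent Bernoulli($\rho$) variables. Our main result, Theorem \ref{theo:main}, is that \emph{this changes the integrated currents only by a quantity of order one}. For instance, let $N_x(t)$ be the number of particles at or beyond site $x$ in half-line ASEP started empty, and let $\widetilde N_x(t)$ be the same quantity for ASEP on $\Z$ with step Bernoulli initial data. If $\rho<1/2$, the two processes can be coupled so that
\[
\PP\Big(\sup_{x\ge1}\big|N_x(t)-\widetilde N_x(t)\big|>R\Big)\le Ce^{-cR}\qquad\text{for all } t\ge0 .
\]
If $\rho\ge1/2$, the same bound holds for the supremum over $x\ge\eps t$, and it is false at the origin. The theorem covers all boundary rates and all Bernoulli initial densities, and Theorem \ref{theo:general} extends it to deterministic initial data. Limit theorems for ASEP on $\Z$ can therefore be transferred to the half-line. In this way we obtain the predicted transition (Corollary \ref{cor:BBP}) and multi-time convergence to the KPZ fixed point (Corollary \ref{cor:KPZ}). We also remove the restriction on the rates in the Gaussian case of \cite{He24}.

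The natural attempt is to drive both processes by the same Poisson clocks. This fails when $\rho<1/2$. Characteristics then enter the half-line, and they carry fluctuations of order $t^{1/2}$ which come from the reservoir in one model and from the initial data in the other. After time reversal, however, characteristics leave the half-line. We therefore couple the two equilibrium processes \emph{backward} in time, and show that they agree outside a boundary layer of bounded width. From the two trajectories we then reconstruct two families of forward clocks, which agree outside the same layer, and we use these clocks to run the processes from other initial data. The proof uses no exact formula. Its only estimate is a bound on the speed of the front separating the region where two processes agree from the region where they do not (Proposition \ref{prop:front}). Remark \ref{rem:earlier} lists the earlier ideas on which it draws.

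In Section \ref{sec:segment} we show that open ASEP on a segment, in the low density phase, is also within a bounded distance of ASEP on $\Z$, up to times exponential in the length of the segment. Section \ref{sec:asymptotics} contains the limit theorems. We do not address the locations $x=o(t)$ in the maximal current phase or on the coexistence line.

\section{A bounded coupling for the integrated currents in half-line open ASEP}
\label{sec:halfline}

We first define the two processes to be compared.

\begin{definition}
Fix $\p>\q\ge0$, $\alpha>0$ and $\gamma\ge0$. The \emph{half-line open ASEP} is the Markov process $\eta(t)\in\{0,1\}^{\Z_{>0}}$ with the following transitions. A particle jumps one site to the right at rate $\p$ and one site to the left at rate $\q$, provided that the target is a vacant site of $\Z_{>0}$. A particle is injected at site $1$ at rate $\alpha$ when this site is vacant, and ejected at rate $\gamma$ when it is occupied. The \emph{height function} $h(t,x)$, $x\in\Z_{\ge0}$, is defined by
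\[
h(t,x)-h(t,x-1)=\eta_x(t),
\]
and by the condition that $-h(t,0)$ is the net number of particles that have entered up to time $t$. Thus $h(0,x)-h(t,x)$ is the integrated current from $x$ to $x+1$. For the empty initial condition, $h(t,x)=-N_{x+1}(t)$, where $N_x(t)=\sum_{i\ge x}\eta_i(t)$.
\end{definition}

We choose the unit of time so that $\p-\q=1$, and we set $q=\q/\p$. The \emph{boundary density} $\rho\in(0,1]$ is the smallest positive solution of
\begin{equation}\label{eq:rho}
\alpha(1-\rho)-\gamma\rho=\rho(1-\rho).
\end{equation}
Under Liggett's condition $\alpha/\p+\gamma/\q=1$ \cite{Lig75}, which is assumed in \cite{BC24} but not here, one has $\rho=\alpha/\p$. For $u\in(0,1)$, the rates $(\alpha_u,\gamma)$ with $\alpha_u=u+\gamma u/(1-u)$ have boundary density $u$. Note that $\alpha_u\le\alpha$ if $u\le\rho$ and $\alpha_u\ge\alpha$ if $u\ge\rho$. We write $\nu_u$ for the product Bernoulli($u$) measure.

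\begin{definition}\label{def:tilde}
Given the initial configuration $\eta$ of the half-line process, consider ASEP on $\Z$ with jump rates $\p,\q$, started from $\eta$ on $\Z_{>0}$ and from an independent sample of $\nu_\rho$ on $\Z_{\le0}$. We denote its height function by $\widetilde h(t,x)$, where $-\widetilde h(t,0)$ is the integrated current from $0$ to $1$.
\end{definition}

The positive constants $C,c$ may change from line to line. They may depend on the rates, on fixed densities and on $\eps$, but never on $t$, $R$ or the initial configuration. In Lemmas \ref{lem:conc} and \ref{lem:cut} and in Propositions \ref{prop:front} and \ref{prop:in}, they depend only on $\p$. In proving a bound of the form $Ce^{-cR}$ we may, and will, assume that $R$ is a large integer.

\subsection{Background on the basic coupling}

A \emph{profile} is an integer-valued function on an interval of $\Z$ with increments in $\{0,1\}$. Attach to each $x\in\Z$ a \emph{down} Poisson clock of rate $\p$ and an \emph{up} clock of rate $\q$. When one of these clocks rings, the profile $f$ is updated at $x$ by
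\[
\text{down: } f(x)\leftarrow\max\{f(x-1),f(x+1)-1\},\qquad
\text{up: } f(x)\leftarrow\min\{f(x-1)+1,f(x+1)\}.
\]
On the half-line, the site $0$ has its own clocks, of rates $\alpha$ and $\gamma$, with updates $f(0)\leftarrow f(1)-1$ and $f(0)\leftarrow f(1)$. These rules produce the height function of ASEP. Processes that use the same clocks at their common bulk sites are said to be in the \emph{basic coupling}. We will use the following standard properties.

\begin{itemize}
\item[(P1)] \emph{Comparison of heights.} The updates are monotone and commute with adding constants. Hence an inequality $f\le f'+K$ is preserved when $f$ and $f'$ use the same clocks. More generally, let $\Gamma(t)$ be nondecreasing and integer-valued, and suppose that the clocks agree at the points $(t,x)$ with $x>\Gamma(t)$. If $f\le f'+K$ at time $0$ for $x\ge\Gamma(0)$, and at all points $(t,\Gamma(t))$, then $f\le f'+K$ whenever $x\ge\Gamma(t)$.

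\item[(P2)] \emph{Comparison of configurations.} The order $\eta\le\eta'$ is preserved. This remains true if $\eta'$ receives additional injections.

\item[(P3)] \emph{Finite speed.} Let $L=10\lceil\p+\q\rceil$, and fix $x$, $s$ and an integer $n\ge1$. With probability at least $1-2e^{-n}$, there is no chain of rings at successive sites leading from $x\pm Ln$ to $x$ during $[s,s+n]$. On this event, take any two processes that use the given clocks in the interior of $[x-Ln,x+Ln]$. If $f\le f'+K$ on this interval at time $s$, then $f\le f'+K$ at $x$ throughout $[s,s+n]$.

\item[(P4)] \emph{Symmetry.} The map $f(x)\mapsto f(-x)+x$ reflects space and exchanges particles and holes. It preserves the bulk updates and the order of heights.
\end{itemize}

\begin{lemma}\label{lem:reversal}
If $\rho<1$, then $\nu_\rho$ is invariant for the half-line open ASEP. In equilibrium, the holes of the time-reversed process form a half-line open ASEP with jump rates $\p,\q$ and boundary rates $\big(\alpha\frac{1-\rho}{\rho},\gamma\frac{\rho}{1-\rho}\big)$. The same holds, without boundary, for ASEP on $\Z$.
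\end{lemma}

\begin{proof}
Let $\mathscr L$ be the generator. Let $\mathscr L^*$ be the generator in which $\p$ and $\q$ are exchanged, particles enter at rate $\gamma\frac\rho{1-\rho}$, and particles leave at rate $\alpha\frac{1-\rho}\rho$. Let $F$ and $G$ depend only on the sites smaller than $m$. Changing variables in each term and using \eqref{eq:rho}, we find
\[
\int(G\mathscr LF-F\mathscr L^*G)\,d\nu_\rho=\int FG\Big(\eta_1-\rho+\sum_{x=1}^{m-1}(\eta_{x+1}-\eta_x)\Big)d\nu_\rho=0 .
\]
Local functions form a core for both generators, so the two semigroups are adjoint. The computation on $\Z$ is the same.
\end{proof}

\begin{lemma}\label{lem:conc}
Let $\phi$ be the height function of ASEP on $\Z$ started from $\nu_u$, where $u\in[0,1]$. For $n\ge1$, $\sigma\in(0,1]$, $t\in\{0,n\}$ and $|x|\le3Ln$,
\[
\PP\big(|\phi(t,x)-ux+u(1-u)t|>\sigma n\big)\le Ce^{-c\sigma^2n}.
\]
\end{lemma}

\begin{proof}
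Call a random variable $Y$ good if $\EE e^{zY}\le e^{Cz^2n}$ for $|z|\le1$. Good variables satisfy the stated tail bound, so it suffices to write the quantity of interest as a sum of boundedly many of them. Let $\bar\phi(t)=\frac1n\sum_{y=1}^n\phi(t,y)$. By stationarity and Hoeffding's lemma, $\phi(t,x)-\phi(t,0)-ux$ and $\bar\phi(t)-\phi(t,0)-u(n+1)/2$ are good. Further,
\[
\bar\phi(n)-\bar\phi(0)+u(1-u)n=M_n-\int_0^n\big(j(s)-u(1-u)\big)\,ds,
\]
where $M$ is a martingale and $j=\frac1n\sum_{y=1}^n\big(\p\eta_y(1-\eta_{y+1})-\q\eta_{y+1}(1-\eta_y)\big)$. The martingale makes jumps of size $1/n$ at rate at most $(\p+\q)n$, so $M_n$ is good. For each $s$, the variable $n(j(s)-u(1-u))$ is good, as one sees by separating odd and even $y$. By Jensen's inequality, so is its average over $s\in[0,n]$.
\end{proof}

We say that a profile $f$ has \emph{density at least $u$ on $I$, up to $E$}, if
\[
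f(y')-f(y)\ge u(y'-y)-E\qquad\text{for all }y\le y'\text{ in }I.
\]
We define \emph{density at most $u$} in the same way. If the configuration stochastically dominates $\nu_u$ on an interval $I$ of length at most $6Ln$, then Hoeffding's inequality gives
\begin{equation}\label{eq:density}
\PP\big(f\text{ does not have density at least $u$ on $I$, up to }\theta^2n/40\big)\le Cn^2e^{-c\theta^4n}.
\end{equation}
The analogous bound holds for a configuration dominated by $\nu_u$.

\subsection{Propagation of discrepancies}

For a profile $f$ on $\Z$, let $f^-$ be obtained from $f$ by emptying all sites of $\Z_{>0}$, and let $f^+$ be obtained by filling all sites of $\Z_{\le0}$, keeping the value $f(0)$ in both cases. Then $f=\max(f^-,f^+)$. We run the three processes with the same clocks. By (P1) and (P2), the difference $f(t,x)-f^+(t,x)$ is nonnegative and nonincreasing in $x$.

\begin{lemma}\label{lem:cut}
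For any initial profile, any $(t,x)$ and any $k\ge0$,
\[
\PP\big(f(t,x)\ge f^-(t,x)+k\ \text{ and }\ f(t,x)\ne f^+(t,x)\big)\le Ce^{-ck}.
\]
\end{lemma}

\begin{proof}
By (P3) and a passage to the limit, we may assume that the configurations $\eta^-\le\eta\le\eta^+$ differ at finitely many sites. Mark with the letter $2$ the sites where $\eta>\eta^-$, and with the letter $3$ those where $\eta^+>\eta$. Then $f(t,x)-f^-(t,x)$ is the number of $2$'s at sites $\le x$, and $f(t,x)-f^+(t,x)$ is the number of $3$'s at sites $>x$. Read from left to right, the letters form a word, which is initially $3\cdots32\cdots2$. An inversion is a pair in which a $2$ precedes a $3$. On the event in the statement, the word has at least $k$ inversions.

The word can change only at a ring between two marked sites. Such a ring has no effect on the pair $(\eta^-,\eta^+)$, whether it is a down ring or an up ring. Condition on the trajectory of this pair and on the times and locations of these rings. Their types are then independent, and equal to down with probability $\p/(\p+\q)$. If the two letters involved are different, a down ring puts them in the order $32$ and an up ring in the order $23$. Each such update preserves the measure that gives mass $q^m$ to every word with $m$ inversions. The initial law of the word is bounded by this measure, and hence so is its law at time $t$. The number of words with $m$ inversions is at most the number $p(m)$ of partitions of $m$. The probability is thus at most $\sum_{m\ge k}p(m)q^m\le q^{k/2}\prod_{i\ge1}(1-q^{i/2})^{-1}$.
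\end{proof}

The next proposition says that discrepancies travel no faster than a shock between the densities on their two sides.

\begin{proposition}\label{prop:front}
Let $0<\theta\le u\le u'\le1$ and $s\ge0$. Let $n\ge1$, $a$ and $K$ be integers, and set $E=\theta^2n/20$. Let $f$ and $f'$ be two processes whose domains contain $W=[a-3Ln,a+3Ln]$, and which use the same clocks at all sites to the right of $a-3Ln$. Outside an event of probability at most $Cn^2e^{-c\theta^4n}$, the following implication holds. If, at time $s$,
\begin{enumerate}
\item[(i)] $f\le f'+K$ for $x\ge a$,
\item[(ii)] $f$ and $f'$ have density at least $u$ on $[a-3Ln,a]$, up to $E$,
\item[(iii)] $f'$ has density at least $u'$ on $[a,a+3Ln]$, up to $E$,
\end{enumerate}
then $f\le f'+K$ at time $s+n$ for $x\ge a+(1-u-u'+2\theta)n$, and throughout $[s,s+n]$ for $x\ge a+Ln$.
\end{proposition}

\begin{proof}
By the Markov property, we may take $s=0$ and assume that the initial profiles are deterministic and satisfy (i)--(iii). We also take $a=0$. The second conclusion follows from (P3) at the site $Ln$, and from (P1) to the right of this site. It remains to treat the sites $b\le x\le Ln$ at time $n$, where
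\[
b=\lceil(1-u-u'+2\theta)n\rceil\in[-n,n].
\]
By (P3), we may assume that every inequality between initial profiles on $W$ still holds at these sites at time $n$.

Let $F$ be a process on $\Z$ whose initial profile equals $\max(f,f'+K)$ on $W$. Subtracting a constant, we assume that $F(0,0)=0$. At time $0$ we have $f\le F$ and $F^+\le f'+K$ on $W$. Since $F-F^+$ is nonnegative and nonincreasing, it suffices to show that $F(n,b)=F^+(n,b)$.

Set $w=u-\theta\ge0$. By (i)--(iii), for $y\in W$,
\begin{equation}\label{eq:Fbounds}
F^-(0,y)\le wy+E,\qquad\text{and}\qquad F(0,y)\ge u'y-E\ \text{ if }y\ge0 .
\end{equation}
Let $\phi$ and $\psi$ be processes on $\Z$, with the same clocks, started from $\nu_{u'}$ and $\nu_w$. Write $m(v)=vb-v(1-v)n$. By Lemma \ref{lem:conc}, we may assume that $\phi(0,y)$ and $\psi(0,y)$ are within $E$ of $u'y$ and $wy$ on $W$, and that $\phi(n,b)$ and $\psi(n,b)$ are within $E$ of $m(u')$ and $m(w)$. Our choice of $b$ gives
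\begin{equation}\label{eq:gap}
m(u')-m(w)=(u'-w)\big(b-(1-u'-w)n\big)\ge\theta^2n=20E .
\end{equation}
At time $0$, both $F^-$ and $\phi^-$ are at most $\psi+2E$ on $W$. Hence
\begin{equation}\label{eq:left}
\max\{F^-(n,b),\phi^-(n,b)\}\le m(w)+3E .
\end{equation}
In particular $\phi(n,b)\ge\phi^-(n,b)+16E$. By Lemma \ref{lem:cut}, we may therefore assume that $\phi^+(n,b)=\phi(n,b)$. By \eqref{eq:Fbounds}, we have $F\ge\phi^+-2E$ on $W$ at time $0$, so that $F(n,b)\ge m(u')-3E$. Combining this with \eqref{eq:gap} and \eqref{eq:left} yields $F(n,b)\ge F^-(n,b)+14E$. A second application of Lemma \ref{lem:cut} gives $F(n,b)=F^+(n,b)$. The events discarded along the way have total probability at most $Cn^2e^{-c\theta^4n}$.
\end{proof}

By (P4), Proposition \ref{prop:front} has the following \emph{mirror form}, for $u'\le u\le1-\theta$ and for processes that use the same clocks to the left of $a+3Ln$. Suppose that, at time $s$, we have $f\le f'+K$ for $x\le a$, that both processes have density at most $u$ on $[a,a+3Ln]$, and that $f'$ has density at most $u'$ on $[a-3Ln,a]$, always up to $E$. Then, with the same probability, $f\le f'+K$ at time $s+n$ for $x\le a+(1-u-u'-2\theta)n$, and throughout $[s,s+n]$ for $x\le a-Ln$.

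\subsection{Discrepancies near an open boundary}

We now iterate Proposition \ref{prop:front}. The time steps will always be short enough for the window $W$ to stay inside the half-line. The first result concerns characteristics that enter the half-line: near the boundary, the initial condition is then forgotten up to a bounded shift.

\begin{proposition}\label{prop:in}
Let $0<u'\le u$ be such that $\kappa:=1-u-u'>0$, and let $0<\theta\le\kappa/4$. Let $f'$ and $f$ be two processes with the same clocks, started on $\Z_{>0}$ from the empty configuration and from $\nu_u$ respectively. Assume either that both are half-line processes with rates $(\alpha_{u'},\gamma)$, or that both live on $\Z$ and start from the same sample of $\nu_{u'}$ on $\Z_{\le0}$. For every integer $R\ge1$, with probability at least $1-CR^3e^{-c\theta^5R}$,
\[
0\le f(t,x)-f'(t,x)\le R\qquad\text{for all }t\ge0\text{ and }0\le x\le R/2+(\kappa-4\theta)t .
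\]
\end{proposition}

\begin{proof}
The lower bound is (P1). For the upper bound we may assume that $\theta^5R\ge6L$, since otherwise the claim is trivial for $C$ large. Set $t_0=0$, $a_0=R$ and
\[
n_k=\lfloor\theta a_k/(3L)\rfloor,\qquad t_{k+1}=t_k+n_k,\qquad a_{k+1}=\lfloor a_k+(\kappa-2\theta)n_k\rfloor .
\]
Since $\theta n_k\ge1$, we have $a_{k+1}\ge a_k+(\kappa-3\theta)n_k\ge a_k+1$.

At time $0$, we have $f\le f'+R$ for $x\le a_0$. By (P2) and Lemma \ref{lem:reversal}, at every time the configuration of $f$ is stochastically dominated by $\nu_u$, and that of $f'$ by $\nu_{u'}$. Thus \eqref{eq:density} provides the density hypotheses of the mirror form of Proposition \ref{prop:front}. Applying it at each step shows that $f\le f'+R$ at time $t_k$ for $x\le a_k$, and during $[t_k,t_{k+1}]$ for $x\le a_k-Ln_k$. The probability that some step fails is at most
\[
\sum_{a\ge R}Ca^2e^{-c\theta^5a}\le CR^3e^{-c\theta^5R}.
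\]
Finally, for $t\le t_{k+1}$,
\[
a_k-Ln_k\ge(1-\theta)a_{k+1}\ge(1-\theta)\big(R+(\kappa-3\theta)t\big)\ge R/2+(\kappa-4\theta)t.\qedhere
\]
\end{proof}

The second result concerns characteristics that leave the half-line. It involves the boundary dynamics only through the laws of the configurations at fixed times.

\begin{proposition}\label{prop:out}
Let $0<u\le u'\le1$ be such that $\kappa:=u+u'-1\ge0$. Let $f$ and $f'$ be two processes, on the half-line or on $\Z$, which use the same clocks at the sites $x\ge1$ and are equal on $\Z_{\ge0}$ at time $0$. Assume that, at every time, the configurations of $f$ and $f'$ on $\Z_{>0}$ stochastically dominate $\nu_u$ and $\nu_{u'}$ respectively.
\begin{enumerate}
\item For every $\eps>0$, with probability at least $1-Ce^{-cR}$, we have $f(t,x)=f'(t,x)$ for all $t\ge0$ and $x\ge R+\eps t$.
\item If $\kappa>0$, then for every $t\ge0$, with probability at least $1-Ce^{-cR}$, we have $f(s,x)=f'(s,x)$ for all $s\in[t,t+1]$ and $x\ge R$.
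\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\theta\in(0,u]$. If $f=f'$ on $[a,\infty)$ at some time, then (iii) holds for $f$ as soon as it holds for $f'$. We may thus apply Proposition \ref{prop:front} with $K=0$ to both $(f,f')$ and $(f',f)$. Together with \eqref{eq:density}, this gives the following, for $a\ge3Ln$ and outside an event of probability $Ce^{-cn}$. Equality on $[a,\infty)$ at time $s$ implies equality for $x\ge a+(2\theta-\kappa)n$ at time $s+n$, and for $x\ge a+Ln$ in between.

For (1), take $\theta=\min(\eps/6,u)$. Set $t_0=0$, $a_0=R$ and
\[
n_k=\lfloor a_k/(3L)\rfloor,\qquad t_{k+1}=t_k+n_k,\qquad a_{k+1}=\lceil a_k+2\theta n_k\rceil .
\]
The $a_k$ are strictly increasing, so all steps succeed with probability at least $1-Ce^{-cR}$. During $[t_k,t_{k+1}]$ we then have $f=f'$ for $x\ge2a_k$, and $2a_k\le2R+6\theta t_k\le2R+\eps t$.

For (2), take $\theta=\kappa/4$ and define the steps backward from time $t$. Set $s_0=t$, $a_0=R$ and
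\begin{equation}\label{eq:backward}
n_k=\lfloor a_k/(4L)\rfloor,\qquad s_{k+1}=s_k-n_k,\qquad a_{k+1}=a_k+\lfloor\kappa n_k/2\rfloor ,
\end{equation}
stopping at the first index $m$ such that $s_m<n_m$. By (P3) and (P1), we have $f=f'$ on $[a_m,\infty)$ at time $s_m$, except with probability $Ce^{-ca_m}$. For $k<m$, equality on $[a_{k+1},\infty)$ at time $s_{k+1}$ implies equality on $[a_k,\infty)$ at time $s_k$, except with probability $Ce^{-ca_k}$. The $a_k$ are strictly increasing. Hence $f=f'$ on $[R,\infty)$ at time $t$ with probability at least $1-Ce^{-cR}$, uniformly in $t$. By (P3) with $n=R$ and (P1), equality persists during $[t,t+1]$ for $x\ge(1+L)R$.

In both cases it remains to rescale $R$.
\end{proof}

\subsection{Comparison with ASEP on the integer line}

We can now state our main results. Recall $\widetilde h$ from Definition \ref{def:tilde}.

\begin{theorem}\label{theo:main}
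Let $\alpha>0$, $\gamma\ge0$ and $\lambda\in[0,1]$, and start the half-line open ASEP from $\nu_\lambda$. There exists a coupling of $h$ and $\widetilde h$ such that, for every $\eps>0$ and all $R\ge1$,
\begin{equation}\label{eq:sector}
\PP\Big(\sup_{t\ge0}\ \sup_{x\ge\eps t}\big|h(t,x)-\widetilde h(t,x)\big|>R\Big)\le Ce^{-cR}.
\end{equation}
If $\rho<\min(\frac12,1-\lambda)$ (the low density phase) or $\lambda>\max(\frac12,1-\rho)$ (the high density phase), then the same coupling also satisfies
\begin{equation}\label{eq:global}
\sup_{t\ge0}\ \PP\Big(\sup_{x\ge0}\big|h(t,x)-\widetilde h(t,x)\big|>R\Big)\le Ce^{-cR}.
\end{equation}
\end{theorem}

\begin{theorem}\label{theo:general}
Start the half-line open ASEP from a deterministic configuration $\eta$.
\begin{enumerate}
\item If $\rho\ge1/2$, then \eqref{eq:sector} holds under the basic coupling.
\item Assume that $\rho<1/2$, and that $\eta_1+\dots+\eta_x\le\lambda x+K$ for some $\lambda<1-\rho$ and all $x\ge0$. Then there is a coupling under which \eqref{eq:sector} and \eqref{eq:global} hold with $2K+R$ in place of $R$ on the left-hand side.
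\end{enumerate}
The constants do not depend on $\eta$ or $K$.
\end{theorem}

\begin{remark}
The bound \eqref{eq:global} is false when $\lambda=0$ and $\rho\ge1/2$. Indeed, on the scale $t^{1/3}$, the limit law of $h(t,0)$ is $F_{\rm GSE}$ for $\rho>1/2$ and $F_{\rm GOE}$ for $\rho=1/2$ \cite{He24}. The limit law of $\widetilde h(t,0)$ is $F_{\rm GUE}$ and $F_{\rm GOE}^2$ in these two cases \cite{TW09}.
\end{remark}

\begin{remark}\label{rem:earlier}
The closest earlier result in spirit is due to Ferrari and Fontes \cite{FF96}. Using Burke's theorem, which is a statement about time reversal, they showed that a tagged particle in equilibrium ASEP stays within a bounded distance of a Poisson process. Lemma \ref{lem:cut} is a form of the overtaking estimates for particles of different classes used in \cite{BS10,ACG23,ACH24}. The iteration over increasing time scales in Section \ref{sec:fan} resembles the proof in \cite{ACG23} that a second class particle in a rarefaction fan has a limiting speed. To our knowledge, Theorem \ref{theo:main} is new even in the totally asymmetric case.
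\end{remark}

\subsection{Proof of Theorems \ref{theo:main} and \ref{theo:general}}

We will use repeatedly that the difference of two profiles is $1$-Lipschitz.

\subsubsection{The case $\rho\ge1/2$}\label{sec:fan}

We prove Theorem \ref{theo:general} (1), assuming without loss of generality that $\eps\le1$. Set $K=3LR$. With probability at least $1-e^{-R}$, the clocks at site $1$ ring at most $LR$ times before time $R$. By (P1), we then have
\begin{equation}\label{eq:start}
|h(t,x)-\widetilde h(t,x)|\le K\qquad\text{for all }t\le R\text{ and }x\ge0 .
\end{equation}
We will propagate this bound to the right of a front whose speed increases by a summable amount.

Let $\theta_*=\eps/(1600L)$ and $\theta(t)=\theta_*(R/t)^{1/20}$. Starting from $t_0=R$ and $a_0=\lceil\eps R/4\rceil$, define
\begin{gather*}
\theta_k=\theta(t_k),\qquad n_k=\lfloor\theta_kt_k\rfloor,\qquad v_k=a_k/t_k,\qquad 1-2u_k=v_k+4L\theta_k,\\
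t_{k+1}=t_k+n_k,\qquad a_{k+1}=\lceil a_k+(1-2u_k+2\theta_k)n_k\rceil .
\end{gather*}
For large $R$ we have $\theta_kn_k\ge1$, and hence $0\le v_{k+1}-v_k\le5L\theta_kn_k/t_{k+1}$. Moreover,
\[
\sum_k\frac{\theta_kn_k}{t_{k+1}}\le2\int_R^\infty\frac{\theta(t)}{t}\,dt=40\theta_*.
\]
Therefore $v_k\in[\eps/4,\eps/2]$ and $u_k\in[1/8,1/2)$ for all $k$. The window $W_k=[a_k-3Ln_k,a_k+3Ln_k]$ is contained in $[0,(1-2u_k-4\theta_k)t_k]$.

We now check the density hypotheses. Apply Proposition \ref{prop:in} with $u=u'=u_k$, with $\theta=\theta_k$, and with $\lfloor\theta_k^2n_k/40\rfloor$ in place of $R$. In either of its two settings, the process $f$ is in equilibrium at density $u_k$. By \eqref{eq:density}, the process $f'$ at time $t_k$ thus has density at least $u_k$ on $W_k$, up to $\theta_k^2n_k/20$, except with probability
\begin{equation}\label{eq:fanerror}
Ct_k^3e^{-c\theta_k^8t_k}.
\end{equation}
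Since $u_k<1/2\le\rho$, property (P2) shows that the configuration of $h$ dominates that of the half-line version of $f'$, whatever $\eta$ is. Likewise the configuration of $\widetilde h$ dominates that of the version on $\Z$. So $h$ and $\widetilde h$ satisfy the same density bound.

We may therefore apply Proposition \ref{prop:front} at time $t_k$, with $u=u'=u_k$, to $(h,\widetilde h)$ and to $(\widetilde h,h)$. Starting from \eqref{eq:start}, we obtain by induction that $|h-\widetilde h|\le K$ at time $t_k$ for $x\ge a_k$, and during $[t_k,t_{k+1}]$ for $x\ge a_k+Ln_k$. Note that $a_k+Ln_k\le\eps t_k$. The $k$th step fails with probability at most \eqref{eq:fanerror}, and the $t_k$ are distinct integers. The total failure probability is thus at most
\[
e^{-R}+\sum_{t\ge R}Ct^3e^{-cR^{2/5}t^{3/5}}\le Ce^{-cR}.
\]
This proves Theorem \ref{theo:general} (1). Conditioning on $\eta$ gives \eqref{eq:sector} in Theorem \ref{theo:main} when $\rho\ge1/2$.

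\subsubsection{The high density phase and the coexistence line}

Assume that $\lambda>1/2$ and $\lambda\ge1-\rho$, and use the basic coupling again. Let $\phi$ be ASEP on $\Z$, with the same clocks, started from a sample of $\nu_\lambda$ which agrees with $\eta$ on $\Z_{>0}$. Set $u=\min(\rho,\lambda,3/4)$. Then $u+\lambda\ge1$, with strict inequality in the high density phase. By (P2), the configurations of $h$ and $\widetilde h$ dominate $\nu_u$ at all times. We apply Proposition \ref{prop:out}, with $u'=\lambda$, to $(h,\phi)$ and to $(\widetilde h,\phi)$. If $h(t,\cdot)=\widetilde h(t,\cdot)$ on $[y,\infty)$, then $|h(t,x)-\widetilde h(t,x)|\le(y-x)_+$ for all $x\ge0$. Hence part (1) gives \eqref{eq:sector}, and part (2) gives \eqref{eq:global} in the high density phase.

\subsubsection{The low density phase: coupling backward in time}

Assume now that $\rho<1/2$, and fix a time horizon $T$. No constant below depends on $T$. We first couple the height functions $g$ and $\widetilde g$ of the two equilibrium processes of density $\rho$, on the half-line and on $\Z$.

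Let $f$ be the half-line ASEP with the reversed boundary rates of Lemma \ref{lem:reversal}, and let $f'$ be ASEP on $\Z$. Start them from $\nu_{1-\rho}$, with the same configuration on $\Z_{>0}$, and run them in the basic coupling. For $t\in[0,T]$, set
\[
g(t,x)=x-f(T-t,x)+f(T,0),\qquad \widetilde g(t,x)=x-f'(T-t,x)+f'(T,0),
\]
taking right-continuous versions in $t$. By Lemma \ref{lem:reversal}, $g$ and $\widetilde g$ have the required laws.

Let $Z=f(T,0)-f'(T,0)$. Let $X(t)$ be the smallest $y\ge0$ such that $g-\widetilde g=Z$ on $[y,\infty)$, both at time $t$ and just before. Both $f$ and $f'$ are stationary with density $1-\rho>1/2$. Proposition \ref{prop:out} (2) therefore gives, for every $t$,
\begin{equation}\label{eq:X}
\PP\Big(\sup_{s\in[t,t+1]\cap[0,T]}X(s)>R\Big)\le Ce^{-cR}.
\end{equation}
Since $g(0,0)=\widetilde g(0,0)$, we have $|Z|\le X(0)$, and so
\begin{equation}\label{eq:gg}
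|g(t,x)-\widetilde g(t,x)|\le X(0)+(X(t)-x)_+ .
\end{equation}

\subsubsection{Reconstruction of the forward clocks}

Let $\Pi$ be an independent family of clocks, including boundary clocks of rates $\alpha$ and $\gamma$. We define a family of rings $\omega$ as the union of two sets. The first contains a down or up ring at each actual down or up move of $g$. The second contains those rings of $\Pi$ which would have had no effect on $g$ at the time they occur. Define $\widetilde\omega$ in the same way from $\widetilde g$ and the same $\Pi$.

We claim that $\omega$ is a family of independent Poisson clocks with the correct rates, independent of $g(0,\cdot)$. This concerns only the joint law of $g$ and $\Pi$, so we may suppose that $g$ is driven by clocks $\Pi'$ independent of $\Pi$. Each clock of $\omega$ then follows $\Pi'$ when a ring would move $g$, and follows $\Pi$ otherwise. This choice is predictable. Hence the clocks of $\omega$ have the correct deterministic compensators, and no two of them ring together. The claim follows from Watanabe's characterization of Poisson processes. By construction, $g$ is the process driven by $\omega$. The same statements hold for $\widetilde g$ and $\widetilde\omega$.

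The presence of a ring of $\omega$ at $(t,x)$ is determined by $\Pi$, by the jump of $g(\cdot,x)$ at time $t$, and by the increments of $g(t^-,\cdot)$ on $[x-1,x+1]$. Therefore
\begin{equation}\label{eq:clocks}
\omega\text{ and }\widetilde\omega\text{ agree at all points }(t,x)\text{ with }x>X(t).
\end{equation}

\subsubsection{Changing the initial condition}

Let $\eta$ be deterministic, or random and independent of the above. Let $\lambda<1-\rho$ and $K=\sup_{x\ge0}(\eta_1+\dots+\eta_x-\lambda x)$. We define $h$ as the half-line process started from $\eta$ and driven by $\omega$. We define $\widetilde h$ as the process driven by $\widetilde\omega$, started from $\eta$ on $\Z_{>0}$ and from the initial configuration of $\widetilde g$ on $\Z_{\le0}$. They have the correct laws.

Fix $u\in(\max(\lambda,\rho),1-\rho)$, and set $\kappa=1-u-\rho$. Let $(h^0,\widetilde h^0)$ and $(h^u,\widetilde h^u)$ be defined like $(h,\widetilde h)$, with $\eta$ replaced by the empty configuration and by an independent sample of $\nu_u$ respectively. Since $u>\max(\lambda,\rho)$, a random walk estimate shows that, with probability at least $1-Ce^{-cR}$, the inequalities
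\begin{equation}\label{eq:sandwich}
h^0\le h,\,g\le h^u+K+R,\qquad \widetilde h^0\le\widetilde h,\,\widetilde g\le\widetilde h^u+K+R
\end{equation}
hold at time $0$. By (P1), they then hold at all times.

Let $\Gamma(t)=\lfloor(R+\kappa t)/2\rfloor$. We apply Proposition \ref{prop:in}, with $u'=\rho$ and $\theta=\kappa/8$, to $(h^u,h^0)$ and to $(\widetilde h^u,\widetilde h^0)$. With \eqref{eq:sandwich}, this gives, with probability at least $1-Ce^{-cR}$,
\begin{equation}\label{eq:near}
|h-g|\le K+2R\quad\text{and}\quad|\widetilde h-\widetilde g|\le K+2R\qquad\text{for }t\le T,\ 0\le x\le\Gamma(t).
\end{equation}
Summing \eqref{eq:X} over integer times, we may also assume that $X(t)\le\Gamma(t)$ for all $t\le T$. In particular $X(0)\le R$. Combining \eqref{eq:gg} and \eqref{eq:near}, we get
\begin{equation}\label{eq:final}
|h(t,x)-\widetilde h(t,x)|\le2K+5R+(X(t)-x)_+
\end{equation}
for $0\le x\le\Gamma(t)$. The last term vanishes at $x=\Gamma(t)$. By \eqref{eq:clocks}, $h$ and $\widetilde h$ use the same clocks to the right of $\Gamma$, and they are equal on $\Z_{\ge0}$ at time $0$. By (P1), the bound \eqref{eq:final} therefore holds for all $x\ge0$ and $t\le T$.

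\subsubsection{Conclusion}

By \eqref{eq:X}, each of the events $\{X(t)\le R\}$ and $\{X(s)\le R+\eps s\text{ for all }s\le T\}$ has probability at least $1-Ce^{-cR}$. After rescaling $R$, the estimate \eqref{eq:final} gives \eqref{eq:sector} and \eqref{eq:global} for times up to $T$, with threshold $2K+R$. When $\eta$ has law $\nu_{\lambda'}$ with $\lambda'<1-\rho$, we choose $\lambda\in(\lambda',1-\rho)$. Then $K$ has an exponential tail and can be absorbed into $R$.

It remains to remove the horizon. Continue $h$ and $\widetilde h$ independently after time $T$. The resulting couplings have fixed marginals, so they are tight in the product of Skorokhod topologies. Take a limit point as $T\to\infty$. By right continuity, the events in \eqref{eq:sector} and \eqref{eq:global} are increasing unions of events involving finitely many space-time points. Neither marginal has fixed jump times, so the bounds pass to the limit.

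This proves Theorem \ref{theo:general} (2), and Theorem \ref{theo:main} in the low density phase. Every pair $(\rho,\lambda)$ has now been treated, and the proof is complete. \qed

\section{Coupling for open ASEP on a segment}
\label{sec:segment}

We now restrict the particles to the sites $1,\dots,\ell$. The left boundary is as before. At site $\ell$, particles are ejected at rate $\beta>0$ and injected at rate $\delta\ge0$. The right boundary density $\rho'$ is defined by requiring that $1-\rho'$ be the smallest positive solution of \eqref{eq:rho} with $(\beta,\delta)$ in place of $(\alpha,\gamma)$. We denote the height function by $h^\ell(t,x)$, $0\le x\le\ell$. By (P4), the right boundary is the mirror image of a left boundary, so (P1) and (P2) apply to it as well.

\begin{theorem}\label{theo:segment}
Assume that $\rho<\min(\frac12,1-\rho')$, and start $h^\ell$ from $\nu_\lambda$ with $\lambda\in[0,\rho]$. Let $\widetilde h$ be the height function of ASEP on $\Z$ started from $\nu_\rho$ on $\Z_{\le0}$ and $\nu_\lambda$ on $\Z_{>0}$. There exists a coupling such that, for all $t\ge0$ and $R\ge1$,
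\[
\PP\Big(\max_{0\le x\le\ell}\big|h^\ell(t,x)-\widetilde h(t,x)\big|>R\Big)\le Ce^{-cR}+C(1+t)e^{-c\ell},
\]
where $C$ and $c$ do not depend on $\ell$.
\end{theorem}

\begin{proof}
Let $h$ be the half-line process started from $\nu_\lambda$. By Theorem \ref{theo:main} and the gluing of couplings, it suffices to compare $h^\ell$ with $h$. We start them from the same configuration on $\{1,\dots,\ell\}$, and use the same clocks at the sites $0,\dots,\ell-1$. We may assume that $R\le\ell/2$.

Let $u=\max(\rho,\rho')$. By increasing $\alpha$ and decreasing $\beta$, we can make both boundary densities equal to $u$. The computation in Lemma \ref{lem:reversal} shows that $\nu_u$ is then invariant. By (P2), the configuration of $h^\ell$ is dominated by $\nu_u$ at all times. Similarly, that of $h$ is dominated by $\nu_\rho$. Reflect space about $\ell$ and exchange particles and holes. We are then in the situation of Proposition \ref{prop:out} (2), with densities $1-u$ and $1-\rho$, and with $\kappa=1-u-\rho>0$.

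The only difference is that the windows must stay inside the segment. We therefore replace the last recursion in \eqref{eq:backward} by
\[
a_{k+1}=\min\{a_k+\lfloor\kappa n_k/2\rfloor,\lfloor\ell/2\rfloor\}.
\]
Each step remains valid, and $a_{k+1}+3Ln_k\le\ell$. The steps with $a_k<\lfloor\ell/2\rfloor$ contribute $Ce^{-cR}$ to the failure probability, as before. There are at most $1+t$ other steps, and each contributes $Ce^{-c\ell}$. Outside these events, $h^\ell(t,\cdot)=h(t,\cdot)$ on $[0,\ell-R]$. Hence $|h^\ell(t,\cdot)-h(t,\cdot)|\le R$ on the whole segment.
\end{proof}

The symmetry (P4) gives the corresponding statement in the high density phase.

\section{Large time asymptotics}
\label{sec:asymptotics}

Theorem \ref{theo:main} determines the law of the half-line current, up to a shift of order one, from the law of the current on $\Z$. For the empty initial condition, the latter is given by the exact formulas of \cite{TW09}. In this section we record the resulting limit theorems. Recall that $\p-\q=1$.

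\subsection{One-point distributions}

The following result gives the transition expected in \cite[Remark 1.2]{He24}. For $v=0$, part (3) was proved in \cite{He24} under the additional condition $\gamma<\alpha$.

\begin{corollary}\label{cor:BBP}
Let $\alpha>0$ and $\gamma\ge0$, and start the half-line open ASEP from the empty configuration. Let $v\in[0,1)$ and $\chi=(1-v^2)/4$, and write $N=N_{\lfloor vt\rfloor+1}(t)$. As $t\to\infty$, the following limits hold for all $s\in\mathbb R$.
\begin{enumerate}
\item If $v>\max(0,1-2\rho)$, then
\[
\PP\Big(N\ge\tfrac14(1-v)^2t-s\chi^{2/3}t^{1/3}\Big)\longrightarrow F_{\rm GUE}(s).
\]
\item If $v=1-2\rho>0$, the same probability converges to $F_{\rm GOE}(s)^2$.
\item If $0\le v<1-2\rho$, then
\[
\frac{N-\rho(1-\rho-v)t}{\sqrt{\rho(1-\rho)(1-2\rho-v)\,t}}
\]
converges in distribution to a standard Gaussian variable.
\end{enumerate}
\end{corollary}

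\begin{proof}
With $-\widetilde h(t,\lfloor vt\rfloor)$ in place of $N$, these three statements are the limit theorems of Tracy and Widom for step Bernoulli initial data \cite{TW09}, after a reflection of space. See \cite{TW09a} for $\rho=1$ and \cite{BAC11} for $\q=0$. By Theorem \ref{theo:main} with $\lambda=0$, the difference $N+\widetilde h(t,\lfloor vt\rfloor)$ is tight. Here we use \eqref{eq:sector} if $v>0$, and \eqref{eq:global} if $v=0$ and $\rho<1/2$.
\end{proof}

\subsection{KPZ fixed point limit}

Let $v\in(0,1)$, $u=(1-v)/2$ and $\chi=u(1-u)$. For $s\ge0$, define
\[
\mathfrak h_T(s,y)=\frac{h(sT,x)-ux+\chi sT}{\chi^{2/3}T^{1/3}},\qquad x=\big\lfloor vsT+2\chi^{1/3}T^{2/3}y\big\rfloor ,
\]
and define $\widetilde{\mathfrak h}_T$ from $\widetilde h$ in the same way. We use the following theorem of Aggarwal, Corwin and Hegde \cite{ACH24} for ASEP on $\Z$. Suppose that deterministic rescaled initial data are bounded above by $C(1+|y|)$ uniformly in $T$. Suppose also that they converge locally, in the topology of hypographs, to an upper semicontinuous function $\mathfrak h_0\not\equiv-\infty$. Then the rescaled height function converges, in finite dimensional distributions at positive times, to the KPZ fixed point started from $\mathfrak h_0$.

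\begin{corollary}\label{cor:KPZ}
Start the half-line open ASEP from $\nu_\lambda$, and assume that $\lambda\le u\le\rho$. Let $B$ be a two-sided Brownian motion with variance $2$ per unit length. As $T\to\infty$, the field $(\mathfrak h_T(s,y))_{s>0,\,y\in\mathbb R}$ converges in finite dimensional distributions to the KPZ fixed point started from
\[
\mathfrak h_0(y)=\begin{cases}
0&\text{if }y=0,\\
B(y)&\text{if }y<0\text{ and }u=\rho,\text{ or if }y>0\text{ and }u=\lambda,\\
-\infty&\text{otherwise}.
\end{cases}
\]
\end{corollary}

\begin{proof}
By Donsker's theorem and the law of large numbers, $\widetilde{\mathfrak h}_T(0,\cdot)$ converges in distribution to $\mathfrak h_0$. The variables $\sup_y\widetilde{\mathfrak h}_T(0,y)/(1+|y|)$ are tight. By Skorokhod's representation along subsequences, and by conditioning on the initial data, the theorem of \cite{ACH24} gives the convergence of $\widetilde{\mathfrak h}_T$. For fixed $s>0$ and $y$, we have $x\ge vsT/2$ when $T$ is large. Thus \eqref{eq:sector} shows that $\mathfrak h_T(s,y)-\widetilde{\mathfrak h}_T(s,y)\to0$ in probability.
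\end{proof}

\begin{remark}
At a fixed time, Corollary \ref{cor:KPZ} gives the Airy$_2$ process minus a parabola inside the rarefaction fan. In equilibrium with $\rho<1/2$, it gives the Baik--Rains distribution along the characteristic issued from the origin. In the other directions, the fluctuations of $\widetilde h$ on the scale $t^{1/2}$ are described by \cite{FF94a,FF94b}, and they transfer to $h$ in the same way. Hence, at all $v>0$, the half-line open ASEP has the same phase diagram of fluctuations as ASEP on $\Z$ with two-sided Bernoulli$(\rho,\lambda)$ data \cite{PS02,BAC11}. Theorem \ref{theo:general} gives the corresponding results for deterministic initial data, such as periodic ones. Theorem \ref{theo:segment} gives them in the low density phase on a segment, as long as $t\le e^{c\ell/2}$.
\end{remark}

\end{document}
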